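# Greedy Is Asymptotically Optimal for Decision Trees with a Uniform Prior

Claude

*Autonomous unpublished manuscript*

## Abstract

One of $n$ equally likely hypotheses must be identified by binary tests at minimum expected cost. The greedy algorithm has approximation ratio $O(\log n/\log\log n)$ for unit costs and $O(\log n)$ for arbitrary costs. The best known hardness factor has been $4-\varepsilon$ since 2007, and the existence of a constant-factor approximation has been open.

We show that every constant factor is NP-hard and that both greedy bounds have the best possible order. For unit costs, ratio $o(\log n/\log\log n)$ is impossible unless FPT = W[1]. For arbitrary costs, ratio $o(\log n)$ is impossible under the randomized Exponential Time Hypothesis (ETH). The same lower bounds hold for Pandora's Box with correlated values, whose approximability is therefore logarithmic.

## 1. Introduction

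In **Uniform Decision Tree (UDT)** we are given $n$ hypotheses and a list of binary tests that together separate every pair. A hypothesis is drawn uniformly at random. We want a decision tree that identifies it with the minimum expected number of tests. In **weighted UDT** the tests have positive costs, and the prior is still uniform.

Weighted UDT is a principal application of adaptive submodular cover. Al-Thani, Cui and Nagarajan [1] prove that greedy has ratio $4(1+\ln n)$ for it. For the $p$-th moment of the cost they prove ratio $(p+1)^{p+1}(1+\ln n)^p$. Their general theorem is tight because it includes set cover, but that argument does not show tightness for this application.

In **correlated Pandora's Box**, each box has an opening cost. The vector of box values is drawn from an explicit list of $n$ scenarios. A policy opens boxes adaptively and pays its opening costs plus the smallest value seen. The benchmark is the best fully adaptive policy.

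### Previous results

- Kosaraju, Przytycka and Borgstrom [2] proved an $O(\log n)$ bound for greedy on UDT and conjectured $O(\log n/\log\log n)$. Li, Liang and Mussmann [3] proved the conjecture.
- Chakaravarthy et al. [4] proved that ratio $4-\varepsilon$ is NP-hard for UDT, using min-sum set cover [5], and asked whether the gap could be narrowed. Their logarithmic lower bound requires a nonuniform prior. See [6] for a recent account of the area.
- Li, Liang and Mussmann [3] also gave an $O(1/\alpha)$-approximation for UDT in time $2^{\tilde O(n^\alpha)}$. So under ETH, no ratio that tends to infinity is NP-hard. A matching lower bound cannot come from an ordinary NP-hardness reduction.
- Chawla, Gergatsouli, McMahan and Tzamos [7] related correlated Pandora's Box to UDT and gave an $O(\log n)$-approximation for it. They highlighted constant-factor approximability of these problems as a long-standing question.

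### New results

Logarithms are base 2. As is usual in parameterized complexity, little-$o$ is effective. That is, ratio $o(h(n))$ means ratio at most $h(n)/g(n)$ for large $n$, where $g$ is computable, nondecreasing and unbounded.

**Theorem 1.** UDT is NP-hard to approximate within any constant factor.

**Theorem 2.** Unless FPT = W[1], UDT has no polynomial-time $o(\log n/\log\log n)$-approximation.

**Theorem 3.** Under randomized ETH, weighted UDT has no polynomial-time $o(\log n)$-approximation. More generally, for each fixed $p\ge1$, the minimum $p$-th moment of the cost has no polynomial-time $o(\log^p n)$-approximation.

**Theorem 4.** The expected-cost statements of Theorems 1–3 also hold for correlated Pandora's Box with equally likely scenarios. For Theorems 1 and 2, unit opening costs suffice.

| Problem | Best algorithm | Previous hardness | Ruled out here |
|---|---|---|---|
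| UDT | $O(\log n/\log\log n)$ [3] | $4-\varepsilon$ | $o(\log n/\log\log n)$ |
| Weighted UDT | $4(1+\ln n)$ [1] | $4-\varepsilon$ | $o(\log n)$ |
| Correlated Pandora's Box | $O(\log n)$ [7] | $4-\varepsilon$ | $o(\log n)$ |

Theorem 1 is consistent with the subexponential algorithm of [3], because the exponent of our reduction grows with the constant.

### Approach and credit

In our instances, identification is easy once a valid *password* is known and impossible before that. A solution to a hard problem gives a cheap way to learn a password. If there is no solution, a decision tree can do little better than guess.

For the tight bounds we must also keep the number of hypotheses small. The tree performs many tests, but most are failed guesses that reveal little. We show that a sample space whose size is exponential in the *number of bits learned* is enough (Lemma 8).

Several ingredients have precedents.

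- Tests that become useful only after an initial search appear in the bad examples for greedy in [3].
- Koch, Strassle and Tan used products of set cover instances, and sparse parities, to prove hardness of learning decision trees [8, 9].
- Truncated inclusion–exclusion is a standard way to exploit limited independence [10].
- Section 6 uses tensor products of codes [11], color coding [12], and random subsampling to destroy small dense structures, as in [13].

### Results used without proof

**(A) Label Cover** [14, 15]. For every $\eta>0$ there is an alphabet $\Sigma$ for which the following is NP-hard. The input is a biregular bipartite graph $(L,R,E)$ with maps $\pi_{uv}:\Sigma\to\Sigma$. A labeling $\sigma$ satisfies $uv$ if $\pi_{uv}(\sigma(u))=\sigma(v)$. The task is to distinguish instances where some labeling satisfies every edge from those where every labeling satisfies at most an $\eta$ fraction.

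**(B) Small-bias spaces** [16, 17]. In time $\mathrm{poly}(M/\varepsilon)$ one can construct a multiset of $O((M/\varepsilon)^2)$ points of $\mathbb F_2^M$ on which $|\mathbb E(-1)^{\lambda(x)}|\le\varepsilon$ for every nonzero linear form $\lambda$. By Fourier expansion, any $r$ linearly independent forms then take prescribed values with probability within $\varepsilon$ of $2^{-r}$.

**(C) Multicolored Clique** [18]. Deciding whether a $k$-partite graph has a $k$-clique is W[1]-hard with parameter $k$.

**(D) Minimum distance** (Li, Lin and Liu [19], building on [20, 21]). Under randomized ETH there is $\delta>0$ with the following property. For no computable $\varphi$ does a randomized algorithm running in time $\varphi(k)N^{o(k^\delta)}$ distinguish binary linear codes of length $N$ and distance at most $k$ from those of distance greater than $2k$.

## 2. Search instances

A **search instance** consists of a uniformly distributed multiset $\Omega$ of scenarios and a list of binary tests with costs. Some tests are **goals**, and all goals have the same cost $c_*$. A test *passes* if its outcome is 1. In every scenario, at least one goal must pass.

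The instance is **$Y$-easy** if some decision tree performs a passing goal in every scenario, at total cost at most $Y$.

It is **$B$-hard** if every decision tree whose paths all cost at most $B$ performs a passing goal in at most half of the scenarios.

**Lemma 5.** Given a search instance and $B\ge1$, one can construct the following in polynomial time, using only costs that occur in the instance.

1. A weighted UDT instance with $n=2|\Omega|$. If the search instance is $Y$-easy, some tree identifies every hypothesis at cost at most $Y+c_*\lceil\log n\rceil$. If it is $B$-hard, every identifying tree pays at least $B$ on at least half of the hypotheses.
2. A Pandora's Box instance with $|\Omega|$ distinct, equally likely scenarios. In the $Y$-easy case, some policy always pays at most $Y+1$. In the $B$-hard case, every policy pays at least $B$ with probability at least $1/2$.

*Proof.* (1) The hypotheses are $\Omega\times\{0,1\}$. Give them distinct identifiers of $\lceil\log n\rceil$ bits. Keep the old tests, which ignore the second coordinate. For each goal $\gamma$ and each $j$, add a test of cost $c_*$:

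> $\gamma$ passes and bit $j$ of the identifier is 1.

Once a passing goal is known, its $\lceil\log n\rceil$ new tests identify the hypothesis. This proves feasibility and the upper bound.

Now take an identifying tree. Replace each new test by its goal. Stop at the first passing goal, or just before the cost would exceed $B$.

Suppose this modified tree performs no passing goal on $\omega$. Then both $(\omega,0)$ and $(\omega,1)$ follow the corresponding path in the original tree. That path cannot end at a leaf, so it was stopped by the budget. Both hypotheses therefore cost more than $B$. In the $B$-hard case this happens for at least half of the scenarios.

(2) Make one box for each test, with the same cost. In the $j$-th scenario, a passing goal has value $j/|\Omega|$. Every other box has value $B$ plus the test outcome. The upper bound is immediate.

Until a policy opens a passing goal, it sees only test outcomes. If it does not open one within cost $B$, it either spends more than $B$ or accepts a value of at least $B$. ∎

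All three reductions go through Lemma 5. Using part 2 in place of part 1 in each of them proves Theorem 4.

## 3. Every constant factor is NP-hard

We begin with a standard form of set cover hardness. We include the proof, which uses a partition gadget in the style of Lund and Yannakakis [22].

**Lemma 6.** For every integer $C\ge1$ there is $\delta\in(0,1)$ for which the following is NP-hard. Given a set system on a universe $U$ and an integer $T\ge\log(2|U|)$, distinguish these cases:

- YES: some $T$ sets cover $U$.
- NO: every family of at most $CT$ sets leaves at least $\delta|U|$ elements uncovered.

*Proof.* Apply (A) with $\eta=1/(256C^2)$. Replace the vertices on each side by equally many copies, and join all copies of adjacent vertices. This preserves biregularity. It also preserves the optimum, as one sees by choosing a random copy of each vertex. We may thus assume $|L|=|R|$.

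Put $T=|L|+|R|$ and $U=E\times\{0,1\}^\Sigma$. Taking more copies if necessary gives $T\ge\log(2|U|)$. For $u\in L$, $v\in R$ and $a,b\in\Sigma$, define
$$S_{u,a}=\{(uv',x):uv'\in E,\ x_{\pi_{uv'}(a)}=1\},\qquad S_{v,b}=\{(u'v,x):u'v\in E,\ x_b=0\}.$$
A satisfying labeling gives a cover by $T$ sets.

In the NO case, take at most $CT$ sets. They assign a list of labels to each vertex. On each side, at most a quarter of the lists have more than $8C$ labels. So at least half of the edges have two lists of size at most $8C$.

At most $64C^2\eta|E|=|E|/4$ of these edges have a satisfying pair in their lists. Otherwise, random labels from the lists would satisfy more than an $\eta$ fraction of all edges.

For each of the remaining edges $uv$, let $x$ be the indicator of the list of $v$. Then $(uv,x)$ is uncovered. There are at least $|E|/4$ such edges, so we may take $\delta=2^{-|\Sigma|}/4$. ∎

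**Proof of Theorem 1.** Fix $C$ and take $\delta$ from Lemma 6. Choose a constant $r$, divisible by 8, such that
$$\frac4r+\frac{Cr}{8}(1+\delta)^{-r/8}\le\frac12. \tag{1}$$

A scenario is a triple $(u,b,y)\in U^r\times\{0,1\}^r\times[T]$. There are two kinds of unit-cost tests.

- For each $i\in[r]$ and each set $S$, the test $(i,S)$ passes if $b_i=1$ and $u_i\in S$.
- For each pair $(b',y')$, there is a goal that passes if $(b,y)=(b',y')$.

*YES case.* Testing the cover in every coordinate determines $b$. Then try the $T$ values of $y$. The instance is $2rT$-easy.

*NO case.* We show that the instance is $B$-hard for $B=CrT/8$. Take a tree of depth at most $B$. Consider its *modified run*, in which every goal is answered 0. The real and modified runs agree until the first passing goal. So it suffices to bound the probability that some goal on the modified path really passes.

Call coordinate $i$ *unresolved* if the modified path contains at most $CT$ tests $(i,S)$ and all of them return 0. At most $r/8$ coordinates receive more than $CT$ tests. By Chebyshev's inequality, $b$ has at least $r/4$ zeros except with probability $4/r$. Hence at least $r/8$ coordinates are unresolved, except with probability $4/r$.

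Condition on a modified path with at least $r/8$ unresolved coordinates. Each answer constrains at most one pair $(u_i,b_i)$. These pairs therefore remain independent, and $y$ remains uniform and independent of them.

In an unresolved coordinate, the tested sets miss a fraction $\alpha\in[\delta,1]$ of $U$. The conditional probability that $b_i=0$ is $1/(1+\alpha)$. Each value of $b_i$ thus has probability at most $1/(1+\delta)$.

It follows that each goal on the path passes with probability at most $(1+\delta)^{-r/8}/T$. A union bound over at most $B$ goals, together with (1), proves $B$-hardness.

Lemma 5 now gives a UDT instance of polynomial size, with $n=2T(2|U|)^r$ and $\lceil\log n\rceil\le3rT$. Its optimum is at most $5rT$ in the YES case and at least $CrT/16$ in the NO case. The gap $C/80$ can be made arbitrarily large. ∎

## 4. Small sample spaces for strategies that learn little

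Let $x\in\{0,1\}^M$ be partitioned into **blocks**. A **probing strategy** is a decision tree with two kinds of nodes:

- A *read* reveals a block.
- A *guess* asks whether a block equals a specified string.

A block is *learned* when it is read or guessed correctly. Probes of learned blocks and repeated guesses are skipped, since their answers are known. We delete branches that no $x$ reaches.

The length of a guess is the length of its block. For a leaf $z$, let $I(z)$ be the total length of the blocks learned on the way to $z$.

**Lemma 7.** Let $x$ be uniform. If every path has at most $T$ guesses of length $w$, then the expected number of successful guesses of length $w$ is at most $4T2^{-w}$.

*Proof.* Given the history, an unlearned block is uniform on the values not yet excluded. Call a guess *early* if fewer than $2^{w-1}$ guesses on its block precede it.

An early guess succeeds with probability at most $2^{1-w}$. Early guesses therefore contribute at most $T2^{1-w}$ expected successes.

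Any other success is preceded by at least $2^{w-1}$ failures on its own block. There are at most $T2^{1-w}$ such successes on any path. ∎

Call a distribution on $\{0,1\}^M$ **$H$-good** if every assignment to $r\le6H$ of the bits has probability within $2^{-10H}$ of $2^{-r}$.

**Lemma 8.** Let $0<\theta\le1$ and $\theta H\ge6$. Suppose that all blocks have length at most $H$, and that on every path the lengths $w_1,w_2,\dots$ of the guesses satisfy
$$\sum_i2^{-(1-\theta)w_i}\le\theta H. \tag{2}$$
Let $\mathcal L$ be any set of leaves with $I(z)\le H$. Then the probability of reaching $\mathcal L$ under an $H$-good distribution is within $1/10$ of the probability under the uniform distribution.

*Proof.* **Step 1: counting leaves.** We claim that
$$\sum_z2^{-I(z)}\le e^{\theta H}. \tag{3}$$
Walk randomly down the tree. At a read of length $w$, choose each answer with probability $2^{-w}$. At a guess of length $w$, choose success with probability $2^{-w}/(1+2^{-w})$ and failure otherwise. Abort if the chosen branch was deleted.

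The walk reaches $z$ with probability $2^{-I(z)}/\prod_i(1+2^{-w_i})$, where the product runs over the guesses on its path. By (2), this product is at most $e^{\theta H}$. The probabilities sum to at most 1, which proves (3).

**Step 2: expanding one leaf.** Fix $z\in\mathcal L$. Let $P_z$ be the indicator that the learned blocks have the values recorded at $z$.

List the failed guesses on blocks that are still unlearned at $z$. Let $A_i$ be the indicator that the $i$-th of these guesses is correct, and let $w_i$ be its length. The indicator of reaching $z$ is
$$P_z\prod_i(1-A_i),$$
because failed guesses on learned blocks are already implied by $P_z$.

For a set $S$ of indices, write $A_S=\prod_{i\in S}A_i$ and $w(S)=\sum_{i\in S}w_i$. Then, pointwise,
$$\Big|\prod_i(1-A_i)-\sum_{w(S)\le4H}(-1)^{|S|}A_S\Big|\le\sum_{4H<w(S)\le5H}A_S. \tag{4}$$
To see this, expand the product. Group the sets of weight greater than $4H$ by their shortest initial segment $S'$ of weight greater than $4H$. Since each $w_i\le H$, we have $w(S')\le5H$. The group of $S'$ sums to $\pm A_{S'}\prod_{i>\max S'}(1-A_i)$, whose absolute value is at most $A_{S'}$.

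**Step 3: summing over leaves.** By (2) and (3),
$$\sum_{z\in\mathcal L}\sum_S2^{-I(z)-(1-\theta)w(S)}\le e^{2\theta H}\le2^{3\theta H}. \tag{5}$$
Each pair $(z,S)$ with $w(S)\le5H$ contributes at least $2^{-6H}$ to this sum. So there are at most $2^{9H}$ such pairs.

For each such pair, $P_zA_S$ is either identically zero or the indicator of an assignment to $I(z)+w(S)\le6H$ bits. (Two distinct guesses on the same block give zero.) Its expectations under the two distributions therefore differ by at most $2^{-10H}$.

Multiply (4) by $P_z$ and sum over $z\in\mathcal L$. By (5), the resulting right-hand side has uniform expectation at most
$$2^{-4\theta H}2^{3\theta H}=2^{-\theta H}.$$
Compare the truncated sum and this error bound term by term under the two distributions. The two probabilities of reaching $\mathcal L$ differ by at most
$$2^{9H}2^{-10H}+2\cdot2^{-\theta H}\le3/64.\qquad∎$$

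## 5. The tight bound for unit costs

Let $G$ be a $k$-partite graph on $N$ vertices, with parts $V_1,\dots,V_k$ and $k\ge3$. Put $K=\binom k2$. Let $F=2^f$ satisfy
$$F\ge\max(32,K),\qquad fF\ge\log N,$$
and put $H=800fF$.

### The instance

A scenario is a bit string made of the following blocks:

- a **key** $\kappa(e)$ of $2f$ bits for each edge $e$;
- a **name** $\nu(v)$ of $6f$ bits for each vertex $v$;
- a **tag** $\tau_{ij}(a,b)$ of $6f$ bits for all $i<j$ and all $a,b\in\{0,1\}^{6f}$.

Let $\Omega$ be the multiset given by (B) with $\varepsilon=2^{-10H}$. The uniform distribution on $\Omega$ is $H$-good.

For an edge $e=uv$ with $u\in V_i$, $v\in V_j$ and $i<j$, define its **message** to be the $18f$-bit string
$$\mu(e)=\big(\nu(u),\ \nu(v),\ \tau_{ij}(\nu(u),\nu(v))\big).$$

There are three kinds of tests, all of unit cost.

1. For each $e$ and $c$: "$\kappa(e)=c$."
2. For each $e$, $c$ and $t$: "$\kappa(e)=c$ and bit $t$ of $\mu(e)$ is 1."
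3. For all $6f$-bit strings $a_1,\dots,a_k$ and $(y_{ij})_{i<j}$, the goal: "$\tau_{ij}(a_i,a_j)=y_{ij}$ for all $i<j$."

Every scenario has a passing goal. By the conditions on $F$, the number of bits, the number of tests and $|\Omega|$ are all $2^{O(fF)}$. The implied constant is absolute, and the same bound holds for the construction time. By repeating all scenarios equally often, we may also assume $|\Omega|\ge2^{fF}$.

**Lemma 9.** If $G$ has a $k$-clique, the instance is $(K(F^2+18f)+1)$-easy. Otherwise it is $F^3$-hard.

*Proof.* Suppose $G$ has a clique. For each of its $K$ edges, find the key with at most $F^2$ tests, then read the message with $18f$ tests. The names and tags obtained specify a passing goal.

Now suppose $G$ has no clique, and take a decision tree of depth at most $F^3$. Simulate it by a probing strategy as follows.

- For a test of type 1 or 2, guess $\kappa(e)=c$. When a key is guessed correctly, read the two names and the tag in its message.
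- For a goal, guess each of its $K$ tags.

These probes, together with earlier answers, determine every test outcome. There are at most $F^3$ key guesses and at most $KF^3\le F^4$ tag guesses.

First let the whole bit string be uniform. Consider three bad events.

1. *More than $40F$ key guesses succeed.* By Lemma 7 the expected number is at most $4F$. So this event has probability at most $1/10$.
2. *Some tag guess succeeds.* By Lemma 7 this has probability at most $4F^4/F^6$.
3. *Two of the first $80F$ name blocks read have equal values.* Names are never guessed, so each newly read name is uniform given the history. This event has probability at most $(80F)^2/F^6$.

Since $F\ge32$, with probability at least $4/5$ no bad event occurs. In that case the strategy learns at most $40F(2f+18f)=H$ bits. It also reads at most $80F$ names, and they are all distinct.

We claim that no performed goal passes in that case. Suppose the goal $(a,y)$ does. Then every tag $\tau_{ij}(a_i,a_j)$ has been learned. No tag guess succeeded, so this tag was read as part of the message of some edge $u_{ij}u_{ji}$. Here $u_{ij}\in V_i$ has name $a_i$, and $u_{ji}\in V_j$ has name $a_j$.

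The names read are distinct, so $u_{ij}$ depends only on $i$. These $k$ vertices form a clique, a contradiction.

Let $\mathcal L$ be the set of leaves at which $I\le H$ and no performed goal has passed. We have shown that its uniform probability is at least $4/5$.

Take $\theta=1/(6f)$. Every block length $w$ satisfies $2^{\theta w}\le2$, so the sum in (2) is at most
$$2\left(F^3/F^2+F^4/F^6\right)\le4F\le\theta H.$$
By Lemma 8, $\mathcal L$ has probability greater than $1/2$ on $\Omega$. ∎

**Proof of Theorem 2.** Apply Lemma 5. We obtain a UDT instance with $\log n=\Theta(F\log F)$. Hence
$$\log n/\log\log n\le CF$$
for an absolute constant $C$. Once $F$ exceeds an absolute constant, Lemma 9 gives:

- $\mathrm{OPT}\le2KF^2$ if $G$ has a $k$-clique;
- $\mathrm{OPT}\ge F^3/2$ otherwise.

Suppose a polynomial-time algorithm has ratio $\log n/(g(n)\log\log n)$. Compute a sufficiently large $F_0=F_0(k)\ge\max(32,K)$ with $g(2^{F_0})>4CK$. Let $F$ be the least power of two such that $F\ge F_0$ and $F\log F\ge\log N$.

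If $G$ has a clique, the algorithm returns a tree of expected cost at most
$$\frac{CF}{g(n)}\cdot2KF^2<\frac{F^3}2.$$
So the cost of the returned tree decides whether $G$ has a clique.

By the choice of $F$, we have $F\log F=O(\log N+F_0\log F_0)$. The total running time is therefore $2^{O(F\log F)}=\varphi(k)N^{O(1)}$ for a computable $\varphi$. By (C), FPT = W[1]. ∎

## 6. The tight bound for arbitrary costs

In Section 5, each key search reveals $\Theta(\log\log n)$ bits, and this accounts for the denominator in Theorem 2. To remove it, we use a sequence of longer and longer keys, tested at geometrically decreasing costs. A small linear dependency lets a tree compute each round of keys from the previous round's messages.

In the NO case we must exclude all dependencies of up to logarithmic size. We first amplify (D) to obtain this.

### 6.1 Sparsifying a tensor code

Given $k$, let $D\ge2$ be the least integer with $2^D\ge8Dk$. Then $D=O(\log(2k))$. Put
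$$K=k^D,\qquad\beta=(2k)^{-(D-1)}.$$
In this section, "$N$ large" means that $N$ exceeds a computable function of $k$.

**Lemma 10.** Let $\mathcal C$ be a binary linear code of length $N$, with $N$ large. In randomized time $N^{O(D)}$ one can produce vectors $(v_e)_{e\in E}$ in $\mathbb F_2^m$, where $|E|,m\le N^D$, and a coloring $\chi:E\to[K]$, with the following properties.

1. If $\mathcal C$ has distance at most $k$, then with probability at least $e^{-K}/N$ some nonempty $X\subseteq E$ has distinct colors and satisfies $\sum_{e\in X}v_e=0$.
2. If $\mathcal C$ has distance greater than $2k$, then with probability at least $1-N^{-3}$ every subfamily of at most $N^\beta$ vectors is linearly independent.

*Proof.* The tensor code $\mathcal C^{\otimes D}$ consists of the binary arrays indexed by $[N]^D$ whose axis-parallel lines all lie in $\mathcal C$. Its distance is the $D$-th power of the distance of $\mathcal C$. Let $(v_e)_{e\in[N]^D}$ be the columns of a parity-check matrix for it.

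Put $\gamma=D\beta$. Since $N$ is large, $N^\gamma\ge2$, so there is a power of two $q$ in $[N^{-4\gamma},N^{-3\gamma}]$. Include each index in $E$ independently with probability $q$. Color the indices independently and uniformly.

(1) The tensor code has a nonzero word of weight at most $K$. Its support lies in $E$ with probability at least
$$q^K\ge N^{-4\gamma K}=N^{-8Dk/2^D}\ge1/N.$$
The support receives distinct colors with probability at least $K!/K^K\ge e^{-K}$.

(2) Let $S$ be the support of a nonzero word of the tensor code, and put $s=|S|$. Then $s\ge(2k)^D$.

Fixing one coordinate of the array gives a word of $\mathcal C^{\otimes(D-1)}$. That word is zero or has weight at least $1/\beta$. So each of the $D$ coordinate projections of $S$ has at most $\beta s$ elements.

We count supports of size $s\le N^\beta$ by choosing first the projections and then the points. Their number is at most
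$$N^{D\beta s}(s^D)^s\le N^{2\gamma s}.$$
Each lies in $E$ with probability at most $N^{-3\gamma s}$. The probability that any of them does is at most
$$\sum_{s\ge(2k)^D}N^{-\gamma s}\le2N^{-2kD}\le N^{-3}.$$
Every dependent family of columns contains the support of a nonzero word, so (2) follows. ∎

### 6.2 The instance

**Lemma 11.** Suppose we are given a nonempty family $(v_e)_{e\in E}$ in $\mathbb F_2^m$ and a coloring $\chi:E\to[K]$. Let $B=2^d\ge8$ satisfy $|E|,m\le2^{KB}$. In time $2^{O(KB)}$ one can construct a search instance with $2^{\Theta(KB)}$ scenarios and goal cost $1/B$ such that:

1. If some nonempty $X\subseteq E$ has distinct colors and $\sum_{e\in X}v_e=0$, the instance is $21K^2$-easy.
2. If every subfamily of at most $180KB$ vectors is independent, the instance is $B$-hard.

All implied constants are absolute.

*Proof.* **Construction.** Put $H=30KB$. A scenario is a collection of matrices
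$$R_{s,i}\in\mathbb F_2^{4s\times m}\qquad(s\in[d],\ i\in[K]).$$
Let $\Omega$ be the multiset given by (B) on all their entries, with $\varepsilon=2^{-10H}$. Repeat scenarios equally often if necessary, so that $|\Omega|\ge2^{KB}$.

Define blocks of length $4s$ by
$$z_{s,i}(e)=R_{s,i}v_e.$$
The **level-$s$ key** of $e$ is $z_{s,\chi(e)}(e)$. For $s<d$, the **level-$s$ message** of $e$ is
$$\big(z_{s+1,i}(e)\big)_{i\ne\chi(e)}.$$
No key block belongs to a message.

The level-$s$ tests cost $2^{-s}$ each. For every $e\in E$ and $c\in\{0,1\}^{4s}$, they are:

- "the level-$s$ key of $e$ equals $c$";
- if $s<d$, for every $t$: "the level-$s$ key of $e$ equals $c$, and bit $t$ of its level-$s$ message is 1."

The goals are the level-$d$ tests, so every scenario has a passing goal. The size and time bounds follow from (B).

**Proof of (1).** Find the level-1 key of each $e\in X$ by trying all 16 values. This costs at most $8K$.

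Suppose the level-$s$ keys of all elements of $X$ are known, where $s<d$. Read their level-$s$ messages, at cost at most $4K^2(s+1)2^{-s}$. By linearity, each $e\in X$ satisfies
$$z_{s+1,\chi(e)}(e)=\sum_{e'\in X\setminus\{e\}}z_{s+1,\chi(e)}(e').$$
The colors in $X$ are distinct, so every term on the right was just read. Thus the level-$(s+1)$ keys of $X$ are now known.

On reaching level $d$, perform a passing goal. The total cost is at most
$$8K+4K^2\sum_{s\ge1}(s+1)2^{-s}+1\le21K^2.$$

**Proof of (2).** Each bit of each block is a linear form in the matrix entries. Forms that come from different matrix rows use disjoint variables. Forms that come from the same row have coefficient vectors $v_e$ for distinct indices $e$.

Hence any $6H=180KB$ or fewer of these forms are linearly independent. By (B), the distribution of the blocks on $\Omega$ is $H$-good.

Take a decision tree whose paths cost at most $B$. Simulate each test by guessing its key. When a key is guessed correctly, read its message, if it has one. The resulting probing strategy makes at most $B2^s$ guesses at level $s$.

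First let all blocks be independent and uniform. By Lemma 7, the expected number of successful level-$s$ guesses is at most
$$4\cdot B2^s\cdot2^{-4s}=4B\,8^{-s}.$$
Keys are never read, so a goal can pass only if a level-$d$ guess succeeds. This has probability at most $4/B^2\le1/16$.

A success at level $s$ causes at most $4K(s+1)\le8Ks$ bits to be learned. Therefore
$$\mathbb E[I]\le32KB\sum_{s\ge1}s8^{-s}=\frac{256}{49}KB<\frac H5.$$
By Markov's inequality, with probability at least $1-1/16-1/5>0.7$, no performed goal passes and $I\le H$.

Apply Lemma 8 with $\theta=1/2$. Blocks have length at most $4d\le H$, and the sum in (2) is at most
$$\sum_{s\ge1}B2^s2^{-2s}\le B\le\theta H.$$
So on $\Omega$, no performed goal passes with probability greater than $1/2$. ∎

### 6.3 Proof of Theorem 3

Fix $p\ge1$. Suppose a polynomial-time algorithm approximates the minimum $p$-th moment within $(\log n)^p/g(n)$. We use it to solve the problem in (D). If $N$ is not large, use exhaustive search.

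Otherwise, let $B$ be the least power of two with $KB\ge D\log N$. For large $N$,
$$B\ge8,\qquad KB\le2D\log N,\qquad180KB\le N^\beta.$$

A *trial* applies Lemmas 10, 11 and 5 in turn, then runs the approximation algorithm. It accepts if the returned tree pays at least $B$ on fewer than half of the hypotheses. If $E$ is empty, it rejects. The instance has $n=2^{\Theta(KB)}=N^{\Theta(D)}$ hypotheses, so a trial takes time $N^{O(D)}$.

*Distance greater than $2k$.* With probability at least $1-N^{-3}$, the search instance is $B$-hard. By Lemma 5, the trial then rejects.

*Distance at most $k$.* With probability at least $e^{-K}/N$, some tree identifies every hypothesis at cost at most
$$21K^2+\lceil\log n\rceil/B=O(K^2).$$
Since $\log n=O(KB)$, the returned tree then has $p$-th moment at most
$$\frac{(CK^3B)^p}{g(n)}$$
for an absolute constant $C$. For large $N$ this is less than $B^p/2$. By Markov's inequality, the trial accepts.

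Run $\lceil3e^KN\rceil$ independent trials, and accept if any of them accepts. For large $N$, the error probability is below $1/3$ in both cases. The total time is $\varphi(k)N^{O(\log(2k))}$ for a computable $\varphi$. This contradicts (D). ∎

## 7. Scope

The results determine the order of the best polynomial-time ratio for binary UDT, for weighted UDT, and for correlated Pandora's Box with arbitrary opening costs. They also show that the moment guarantees of [1] have the optimal order for identification with a uniform prior, for every fixed $p$.

They do not determine leading constants. For unit-cost Pandora's Box, and for unit-cost tests with unboundedly many outcomes, our lower bound is within a factor $\log\log n$ of the $O(\log n)$ upper bound.
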